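\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[The sharp arithmetic condition for dry Cantor spectrum]{The Dry Ten Martini Problem for $C^2$ cosine-type potentials: the sharp arithmetic condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every $C^2$ cosine-type quasiperiodic Schr\"odinger operator with frequency $\alpha$ has all its gaps open at large coupling if and only if $\beta(\alpha)<\infty$. This extends the Diophantine theorem of Ge, Wang and Xu to the largest possible set of frequencies and disproves its expected extension to all irrationals. We also determine the order of every gap in the coupling constant and, up to an absolute factor, the logarithm of the coupling threshold.
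\end{abstract}
\maketitle

\section{Introduction}

Let $\T=\R/\Z$, let $\alpha$ be irrational and let $V\in C^0(\T,\R)$. We study the operators
\begin{equation}
(H_{\alpha,V,x}\psi)_n=\psi_{n+1}+\psi_{n-1}+V(x+n\alpha)\psi_n,\qquad x\in\T,
\end{equation}
on $\ell^2(\Z)$, mainly for $V=\lambda v$ with large $\lambda>0$. The spectrum $\Sigma_V$ and the integrated density of states (IDS) $N_V$ do not depend on $x$. For $k\in\Z\setminus\{0\}$ put
\[
G_k(V)=\{E:N_V(E)=\{k\alpha\}\},
\]
where $\{\cdot\}$ is the fractional part. By the Gap-Labelling Theorem \cite{JM}, each bounded component of $\R\setminus\Sigma_V$ is the interior of some $G_k(V)$. The $k$-th gap is \emph{open} if $|G_k(V)|>0$ and \emph{collapsed} otherwise. The Dry Ten Martini Problem is to decide whether all gaps are open.

The question was first asked for the almost Mathieu operator. There Cantor spectrum is due to Avila and Jitomirskaya \cite{AJ}, and the non-critical dry statement to Avila, You and Zhou \cite{AYZ}; see \cite{BF} for the critical case. The analytic theory now covers all irrational frequencies. Ge, Jitomirskaya and You proved Cantor spectrum for type~I operators \cite{GJY1} and in the supercritical regime \cite{GJY2}. Li, Xu and Zhou \cite{LXZ} proved that all gaps of supercritical type~I operators are open; see \cite{Ge} for the subcritical counterpart. Outside type~I, analytic potentials can have collapsed gaps at large coupling \cite{LWWZ}.

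In finite regularity the basic class is that of \emph{$C^2$ cosine-type} potentials: functions $v\in C^2(\T,\R)$ with exactly two critical points, both non-degenerate. For Diophantine $\alpha$ and large $\lambda$ their spectrum is a Cantor set \cite{Sinai,WZ,FV}. Under the same hypotheses Ge, Wang and Xu \cite{GWX} proved that all gaps are open, and they expected this to remain true for every irrational $\alpha$ \cite[Remark~1]{GWX}. For weakly Liouville frequencies, positivity of the Lyapunov exponent was obtained by Liang and Kung \cite{LK}.

We find exactly which frequencies are admissible. Let $\|y\|_\T=\operatorname{dist}(y,\Z)$ and
\[
\beta(\alpha)=\limsup_{n\to\infty}\frac1n\log\frac1{\|n\alpha\|_\T},\qquad
B(\alpha)=\sup_{n\ge1}\frac1n\log\frac1{\|n\alpha\|_\T}\ge\log2 .
\]
These two quantities are finite or infinite together.

\begin{theorem}\label{main}
For irrational $\alpha$ the following are equivalent.
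\begin{enumerate}
\item[(i)] $\beta(\alpha)<\infty$.
\item[(ii)] For every $C^2$ cosine-type $v$ there is $\lambda_0(\alpha,v)$ such that all gaps of $H_{\alpha,\lambda v,x}$ are open whenever $\lambda\ge\lambda_0$.
\item[(iii)] The same holds for every $C^\infty$ cosine-type $v$.
\end{enumerate}
\end{theorem}

Both directions come from more precise statements. The first gives the size of each gap.

\begin{theorem}\label{gaps}
Let $v$ be $C^2$ cosine-type and $\beta(\alpha)<\infty$. There is $\lambda_0=C(v)e^{CB(\alpha)}$, with $C$ absolute, such that for all $\lambda\ge\lambda_0$ and $k\ne0$,
\[
\lambda_0^{-|k|}\lambda^{1-|k|}\le|G_k(\lambda v)|\le\lambda_0^{|k|}\lambda^{1-|k|}.
\]
\end{theorem}

For Diophantine $\alpha$, the bounds of \cite{GWX} are $c\lambda^{-10000|k|}\le\lambda^{-1}|G_k|\le C\lambda^{-|k|/10000}$. Theorem~\ref{gaps} identifies the true power of $\lambda$. For the almost Mathieu operator, the exact decay rate in $k$ is found in \cite{GYZ}.

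\begin{theorem}\label{collapse}
Let $\beta(\alpha)=\infty$ and let $\Lambda\subset(0,\infty)$ be countable. Then for a dense set of $v\in C^\infty(\T,\R)$, the operator $H_{\alpha,\lambda v,x}$ has infinitely many collapsed gaps for every $\lambda\in\Lambda$.
\end{theorem}

Thus the all-frequency stability theorem of \cite{LXZ} has no analogue in the $C^\infty$ topology.

The exponential dependence of $\lambda_0$ on $B(\alpha)$ is also necessary. Write $\|v\|_{C^r}=\max_{j\le r}\|v^{(j)}\|_\infty$. The ball $\mathcal U=\{v:\|v-\cos2\pi(\cdot)\|_{C^2}\le1\}$ consists of cosine-type potentials. Let $\lambda_*(\alpha)\in[2,\infty]$ be the infimum of those $\lambda_0\ge2$ for which all gaps are open for all $v\in\mathcal U$ and $\lambda\ge\lambda_0$.

\begin{theorem}\label{threshold}
There is an absolute constant $C$ such that for every irrational $\alpha$,
\[
C^{-1}B(\alpha)\le\log\lambda_*(\alpha)\le CB(\alpha).
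\]
\end{theorem}

\begin{remark}
In particular $\lambda_*$ is unbounded on the Diophantine frequencies. We do not decide whether the spectrum at large coupling must still be a Cantor set when $\beta(\alpha)=\infty$.
\end{remark}

\section{Main Strategy}

The proof has four steps. None of them uses results of \cite{GWX,WZ}.

\smallskip
\textbf{Step 1: Reduction to the resonant sites.} At one fixed energy we remove non-resonant sites by successive Schur complements (Theorem~\ref{induction}). Multiscale analysis for cosine-type potentials goes back to \cite{Sinai,FSW}; see \cite{FV,CSZ} for later versions and \cite{DG} for a scheme based on Schur complements. We also record the number of negative eigenvalues removed. This determines the IDS exactly, and replaces the deformation in $\lambda$ used in \cite{GWX}.

\smallskip
\textbf{Step 2: Opening the $k$-th gap.} If the IDS equals $\{k\alpha\}$, then after finitely many reductions only pairs of sites at distance $|k|$ remain. Sinai's mechanism \cite{Sinai}, the avoided crossing of an increasing and a decreasing branch, then gives Theorem~\ref{gaps}.

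\smallskip
\textbf{Step 3: Creating a ground state.} Put $E_V=\max\Sigma_V$ and
\[
\cH_Vu(x)=u(x+\alpha)+u(x-\alpha)+V(x)u(x).
\]
A \emph{ground state} of $V$ is a positive $u\in C^\infty(\T)$ with $\cH_Vu=E_Vu$. One very good rational approximation of $\alpha$ lets us create a ground state by a small perturbation.

\begin{theorem}\label{ground}
For each $r\ge1$ there are $r'$ and $C_r$ with the following property. Let $V\in C^\infty(\T,\R)$, $q\ge1$, $h=\|q\alpha\|_\T$, and suppose that
\[
M\ge\max\{(2+\|V\|_\infty)^q,\|V\|_{C^{r'}}\},\qquad h\le M^{-C_r}.
\]
Then there is a positive $u\in C^\infty(\T)$ such that
\begin{equation}\label{cone}
|u^{(j)}|<h^{-2j}u\ \ (1\le j\le r),\qquad
|(\cH_Vu-E_Vu)^{(j)}|<h^{2r+1}u\ \ (0\le j\le r).
\end{equation}
For any such $u$, the function $W=(\cH_Vu-E_Vu)/u$ satisfies $\|W\|_{C^r}\le C_rh$, and $u$ is a ground state of $V-W$.
\end{theorem}

\textbf{Step 4: Closing gaps.} Near a ground state the eigenvalue equation averages to a Hill equation. This gives a disc of potentials on whose boundary a certain gap is open and its stable direction winds once. That gap must close inside the disc, as in the topological test for eigenvalue crossings of \cite{HL}. A fixed point argument handles countably many couplings at once and gives Theorem~\ref{collapse}.

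\smallskip
\textbf{Proof of Theorem \ref{main}.} Theorem~\ref{gaps} gives (i)$\Rightarrow$(ii), and (ii)$\Rightarrow$(iii) is trivial. If $\beta(\alpha)=\infty$, Theorem~\ref{collapse} gives a smooth $v\in\mathcal U$ with collapsed gaps at every positive integer coupling, so (iii) fails. \qed

\section{The IDS and Schur complements}

We use the following standard facts; see \cite{DF,JM,J}.

The function $N_V$ is continuous and nondecreasing, and it is locally constant exactly off $\Sigma_V$. It is the limit of the normalized Dirichlet eigenvalue counting functions. The sign changes of a nonzero real solution at energy $E$ have density $1-N_V(E)$, which is twice the rotation number. If $\|V-\tilde V\|_\infty\le\delta$, then $N_V(E-\delta)\le N_{\tilde V}(E)\le N_V(E+\delta)$. Hence $N_V(E)$ is jointly continuous, and $E_V$ and the endpoints of $G_k(V)$ are continuous in $V$.

We have $E\notin\Sigma_V$ if and only if the Schr\"odinger cocycle at $E$ is uniformly hyperbolic. In that case its stable direction at $x=0$, denoted by $s(V,E)\in\R\mathbb P^1$, is continuous in $(V,E)\in C^0\times\R$.

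Finally,
\begin{equation}\label{top}
u\in C^0(\T),\quad u>0,\quad\cH_Vu=Eu\quad\Longrightarrow\quad E=E_V .
\end{equation}
Indeed $u_n=u(x+n\alpha)$ is a bounded solution, so $E\in\Sigma_V$. Moreover, for finitely supported $\phi$ we have $\langle(E-H)u\phi,u\phi\rangle=\sum u_nu_{n+1}|\phi_{n+1}-\phi_n|^2\ge0$.

\smallskip
Let $X$ be a bounded matrix indexed by $S\sqcup Q\subset\Z$, and denote its compressions by $X_S$ and $X_Q$. If $X_Q$ is invertible, the Schur complement onto $S$ is
\[
X[S]=X_S-X_{SQ}X_Q^{-1}X_{QS}.
\]
It is invertible exactly when $X$ is, and then
\begin{equation}\label{schur}
X[S]^{-1}=(X^{-1})_S,\qquad
\|X^{-1}\|\le\|X_Q^{-1}\|+(1+\|X\|\|X_Q^{-1}\|)^2\|X[S]^{-1}\|.
\end{equation}
For $\hat S\subset S$ we have $X[\hat S]=(X[S])[\hat S]$ whenever the right side is defined. For finite matrices $\det X=\det X_Q\det X[S]$, and in the self-adjoint case the numbers of negative eigenvalues add in the same way.

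For self-adjoint $X$, let $\nu(X)$ be the limit of $L^{-1}$ times the number of negative eigenvalues of the compression of $X$ to its indices in $[1,L]$. Clearly $X\le Y$ implies $\nu(X)\ge\nu(Y)$. Suppose that $X$ couples only nearest neighbors in $\Z$ and that the components of $Q$ have bounded length. Then truncation causes only errors of bounded rank, so
\begin{equation}\label{inertia}
\nu(X)=\nu(X_Q)+\nu(X[S]).
\end{equation}
Here the existence of two of the limits implies that of the third.

\section{The Induction Theorem}\label{setup}

\subsection{Normalization}
Let $v$ be $C^2$ cosine-type and $B(\alpha)<\infty$. After rescaling $\lambda$ we may assume $\|v\|_{C^2}\le1$. Fix $c_v>0$ such that $|v'(x)|\ge c_v\operatorname{dist}(x,\{x_{\min},x_{\max}\})$ on $\T$, and $|v''|\ge c_v$ within distance $c_v$ of the two critical points.

In Sections \ref{setup}, \ref{pfgaps}, \ref{pfind} and the Appendix, $C$ and the constants in $\lesssim$ are absolute. We take $\ell_*>0$ sufficiently small, depending only on $c_v$, and assume
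\begin{equation}\label{large}
\eps:=\lambda^{-1}\le e^{-C_0B},\qquad B:=B(\alpha)+\log(1/\ell_*).
\end{equation}
The absolute constant $C_0$ is chosen last.

Fix $E$ with $\lambda E$ in the convex hull of $\Sigma_{\lambda v}$, and put
\[
A(x)=\eps H_{\alpha,\lambda v,x}-E .
\]
Then $\|A\|\le3$ and $\nu(A)=N_{\lambda v}(\lambda E)$. Since $G_k(-V)=-G_{-k}(V)$, we may assume $E\le(\min v+\max v)/2$.

\subsection{Stages}
Let $I(c,\ell)=(c-\ell,c+\ell)\subset\T$. To a radius $\ell\le\ell_*$ we attach
\[
K=\ell^{-1/10},\qquad T=\frac{\log(1/\ell)}{3000B},\qquad\tau=\eps^{T/6}.
\]
By \eqref{large} and the definition of $B(\alpha)$,
\begin{equation}\label{arith}
\tau\le\ell^{100000},\qquad\|j\alpha\|_\T\ge\ell^{1/2}\quad\text{for }0<|j|\le1500T .
\end{equation}

We consider sets $R\subset\T$ of three kinds. Each comes with a base $\Omega\subset R$ and a block $P\subset\Z$. We write $I_\pm=I(c_\pm,\ell)$.

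\smallskip
\noindent\textbf{Case 0} (extremal). $R=\Omega=I(c,\ell)$ and $P=\{0\}$.

\noindent\textbf{Case 1} (non-resonant). $R=\Omega=I_-\cup I_+$ and $P=\{0\}$, where
\begin{equation}\label{nonres}
\|c_+-c_--j\alpha\|_\T>2\ell\quad\text{for all }|j|\le T .
\end{equation}

\noindent\textbf{Case 2} (resonant). $R=I_-\cup I_+$, where $c_+=c_-+m\alpha$ and $0<|m|\le2T$. Here $\Omega=I_-$, $c=c_-$ and $P=\{0,m\}$.

\smallskip
The set $S=S(x)=\{n:x+n\alpha\in R\}$ has bounded gaps. It is the disjoint union of the blocks $n+P$ with $x+n\alpha\in\Omega$. By \eqref{arith} and \eqref{nonres}, distinct blocks are more than $T$ apart, and in Case 2 the two sites of a block are consecutive in $S$.

When $A_{S^c}$ is invertible, put $F(x)=A(x)[S(x)]$. Its off-diagonal entries join only consecutive sites of $S$. For $x\in\Omega$ let $\Phi(x)=F(x)_P$, so that the compression of $F(x)$ to the block $n+P$ is $\Phi(x+n\alpha)$. We name the entries as follows:
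\begin{itemize}
\item in Case 0, $\Phi=(-D)$;
\item in Case 1, $\Phi=(f_\pm)$ on $I_\pm$;
\item in Case 2, $\Phi=\begin{pmatrix}f_-&t\\t&f_+\end{pmatrix}$ in the order $0,m$, and $D=\det\Phi$.
\end{itemize}

Since $S(x)$ jumps, these functions need not be continuous. \emph{All derivatives are taken with the index sets frozen.} For example, $F'(x)$ is the derivative of $y\mapsto A(y)[S(x)]$ at $y=x$. We use the pointwise norm $|X|_2=\|X\|+\|X'\|+\|X''\|$. It satisfies $|XY|_2\le2|X|_2|Y|_2$ and
\begin{equation}\label{inv}
|X^{-1}|_2\lesssim(1+\|X^{-1}\|)^3(1+|X|_2)^2 .
\end{equation}

\begin{definition}
A set $R$ as above is a \emph{stage} of radius $\ell$ if the following hold.
\begin{enumerate}
\item[(H1)] $\|A_{S^c}^{-1}\|\le\ell^{-4}$ for all $x$, and $|\Phi|_2\le K$ on $\Omega$.
\item[(H2)] For all $x$, $\nu(A_{S^c})=0$ in Case 0, and $\nu(A_{S^c})\equiv c_+-c_--2\ell\pmod1$ in Cases 1 and 2.
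\item[(H3)] In Cases 1 and 2, $\pm f_\pm'\ge1/K$. In Case 1, also $|f_\pm(c_\pm)|\le\ell^3$.
\item[(H4)] In Cases 0 and 2, $D''\le-1/K$ on $\Omega$, $|D'(c)|\le\ell^3$ and $D(c)\le\ell^3$.
\end{enumerate}
\end{definition}

\begin{theorem}[Induction Theorem]\label{induction}
There are stages $R_0\supset R_1\supset\cdots$ whose radii satisfy
\begin{equation}\label{radii}
\ell_*^{100}\le\ell_0\le\ell_*,\qquad\ell_n^{1000}\le\ell_{n+1}\le\ell_n^{10}.
\end{equation}
Each of them has the following two properties.
\begin{enumerate}
\item[(P1)] If $a<b$ are consecutive in $S$ and $L=b-a$, then
\[
(\eps/3)^L\le|F_{ab}|\le|F_{ab}|_2\le\eps^Le^{CB(L+T)}.
\]
\item[(P2)] There is a real symmetric matrix function $\tilde\Phi$, of class $C^2$ on $\Omega$ in the usual sense, such that the block diagonal matrix $\tilde F(x)=\bigoplus_{x+n\alpha\in\Omega}\tilde\Phi(x+n\alpha)$ satisfies $|F-\tilde F|_2\le\tau$ for all $x$.
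\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{pfind}.

\begin{remark}\label{model}
Define $\tilde f_\pm,\tilde t,\tilde D$ from $\tilde\Phi$ as above. By \eqref{arith}, they satisfy $|\tilde\Phi|_2\le2K$, and also (H3) and (H4) with $2K$ and $2\ell^3$ in place of $K$ and $\ell^3$.
\end{remark}

\section{Proof of Theorem \ref{gaps}}\label{pfgaps}

Choose $E$ with $N_{\lambda v}(\lambda E)=\{k\alpha\}$, and consider the first stage with $T\ge100|k|$. The initial stage has $T<1$, so \eqref{radii} gives $T\le10^5|k|$. Hence $\ell^{-1}\le e^{CB|k|}$.

\subsection{The resonance equals the label}
By \eqref{inertia}, $\{k\alpha\}=\nu(A_{S^c})+\nu(F)$, and $0\le\nu(F)\le|R|$. We apply (H2). In Case 0 we would get $\|k\alpha\|_\T\le2\ell$, contrary to \eqref{arith}. In the other cases,
\[
k\alpha-(c_+-c_-)\equiv\nu(F)-2\ell\in[-2\ell,2\ell]\pmod1 .
\]
By \eqref{nonres} this excludes Case 1. So we are in Case 2, and \eqref{arith} forces
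\begin{equation}\label{half}
m=k,\qquad\nu(F)=2\ell .
\end{equation}

Note that $\tau\le\eps^{16|k|}$. By (P1) and (P2), on $\Omega$ we have
\[
t_0:=\tfrac12(\eps/3)^{|k|}\le|\tilde t|\le|\tilde t|_2\le t_1:=(e^{CB}\eps)^{|k|}.
\]
For large $C_0$ we also have $\tau\le\ell^{10}t_0$ and $t_1\le\ell^{10}$.

\subsection{The avoided crossing}
At the point $c$, Remark~\ref{model} gives $|(\tilde f_-\tilde f_+)'|\le3\ell^3$ and $\tilde f_-\tilde f_+\le3\ell^3$. Therefore, at $c$,
\[
(\tilde f_-'\tilde f_+)^2+(\tilde f_-\tilde f_+')^2=\big((\tilde f_-\tilde f_+)'\big)^2+2|\tilde f_-'\tilde f_+'|\,\tilde f_-\tilde f_+\lesssim K^2\ell^3 .
\]
So $|\tilde f_\pm(c)|\lesssim K^2\ell^{3/2}$. Since $(\tilde f_+-\tilde f_-)'\ge1/K$ and $K^3\ell^{3/2}=\ell^{6/5}$, there is $x_*\in\Omega$ with $\tilde f_-(x_*)=\tilde f_+(x_*)=:e_*$.

Let $\mu_-\le\mu_+$ be the eigenvalues of $\tilde\Phi$. At distance $d$ from $x_*$, the diagonal entries of $\tilde\Phi-e_*$ have opposite signs and moduli in $[d/2K,2Kd]$. Thus $\mu_-<e_*<\mu_+$, and
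\[
|\mu_\pm-e_*|\ge\frac{|\det(\tilde\Phi-e_*)|}{\|\tilde\Phi-e_*\|}\ge\frac{(d/2K)^2+\tilde t^{\,2}}{2Kd+|\tilde t|}\ge\frac{|\tilde t|}{8K^2}\ge\ell t_0 .
\]
At $x_*$ we have $\mu_+-\mu_-=2|\tilde t|$. Hence $a=\sup\mu_-$ and $b=\inf\mu_+$ satisfy
\begin{equation}\label{ab}
2\ell t_0\le b-a\le2t_1 .
\end{equation}

Put $\mathcal N(y)=|\{\mu_-<y\}|+|\{\mu_+<y\}|$. For each $y$, the ergodic theorem gives $\nu(\tilde F-y)=\mathcal N(y)$ for almost every $x$. The value $\mathcal N(y)$ is less than $2\ell$ for $y<a$, equal to $2\ell$ for $a<y<b$, and greater than $2\ell$ for $y>b$. By (P2) and \eqref{half}, $\mathcal N(-\tau)\le2\ell\le\mathcal N(\tau)$. So
\begin{equation}\label{ab2}
a\le\tau,\qquad b\ge-\tau .
\end{equation}

\subsection{Moving the energy}
For $|s|\le\ell^4/2$ put $F^s=(A-s)[S]$. By (H1), $\nu(A_{S^c}-s)=\nu(A_{S^c})$. Therefore
\begin{equation}\label{move}
N_{\lambda v}(\lambda(E+s))-\{k\alpha\}=\nu(F^s)-2\ell .
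\end{equation}
Moreover $-\partial_sF^s=1+A_{SS^c}(A_{S^c}-s)^{-2}A_{S^cS}$ lies between $1$ and $\ell^{-8}$.

Take $s=3t_1$. By \eqref{ab} and \eqref{ab2},
\[
\nu(F^s)\ge\mathcal N(s-\tau)>2\ell>\mathcal N(\tau-s)\ge\nu(F^{-s}).
\]
By \eqref{move}, $|G_k(\lambda v)|\le6\lambda t_1$.

Now take $s=\ell^9t_0/2$. By \eqref{ab}, either $b\ge\ell t_0$ or $a\le-\ell t_0$. In the first case $\nu(F^s)\le\mathcal N(\ell t_0/2+\tau)\le2\ell$. Then \eqref{move} and the monotonicity of the IDS give $\lambda[E,E+s]\subset G_k(\lambda v)$. In the second case we get $\lambda[E-s,E]\subset G_k(\lambda v)$ in the same way. Altogether,
\[
(e^{-CB}\eps)^{|k|}\le\lambda^{-1}|G_k(\lambda v)|\le(e^{CB}\eps)^{|k|}.
\]
This is the theorem with $\lambda_0=e^{C_0B}=\ell_*^{-C_0}e^{C_0B(\alpha)}$. Undoing the normalization of $v$ only changes $C(v)$. \qed

\section{Proof of Theorem \ref{collapse}}

\subsection{A loop of open gaps}
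Let $\D$ be the closed unit disc in $\mathbb C$.

\begin{lemma}\label{loop}
Let $\beta(\alpha)>0$ and let $Z$ be a compact connected metric space. Let $V_\zeta,u_\zeta\in C^\infty(\T)$ depend continuously on $\zeta\in Z$, with $u_\zeta$ a ground state of $V_\zeta$. Put $E_\zeta=E_{V_\zeta}$. For any $r$ and $\delta>0$ there exist
\begin{itemize}
\item an integer $k\neq0$ with $\{k\alpha\}>1-\delta$,
\item a continuous family $V_{\zeta,z}\in C^\infty(\T)$, $(\zeta,z)\in Z\times\D$, with $\|V_{\zeta,z}-V_\zeta\|_{C^r}<\delta$,
\item a continuous map $\Theta:Z\times\R\mathbb P^1\to\partial\D$,
\end{itemize}
such that for $|z|=1$ the potential $V=V_{\zeta,z}$ satisfies
\begin{equation}\label{wind}
E_\zeta\in\operatorname{int}G_k(V),\qquad\re\big(\bar z\,\Theta(\zeta,s(V,E_\zeta))\big)>0 .
\end{equation}
\end{lemma}

\begin{proof}
We use an explicit Hill equation of von Neumann--Wigner type. Let
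\[
w(t)=\pi^2-2\pi\sin2\pi t-\cos^4\pi t>0,\qquad
\varphi(t)=\cos(\pi t)\exp\Big(-\int_0^t\cos^2\pi s\,ds\Big).
\]
Then $\varphi''+w\varphi=0$ and $\varphi(t+1)=-e^{-1/2}\varphi(t)$. So the monodromy $\mathcal M(t)$ of this equation from $t$ to $t+1$ is hyperbolic, with stable line $\mathcal L(t)=\R(\varphi(t),\varphi'(t))$. This line turns strictly monotonically because $w>0$, and $\varphi$ has one zero per period. Hence $\mathcal L:\T\to\R\mathbb P^1$ is a homeomorphism.

Write $u=u_\zeta$, normalized so that $\rho(x)=1/(u(x)u(x+\alpha))$ has mean one. Put $\sigma=u^2/\int u^2$. Since $\beta(\alpha)>0$, there is a sequence of integers $p$ along which $\omega=\{p\alpha\}\to0^+$ and $|p|^r\omega^2\to0$. For $z=|z|e^{2\pi iy}$ define
\[
V_{\zeta,z}(x)=V_\zeta(x)+\frac{\omega^2|z|}{\int u^2}\,w(px+y).
\]
The perturbation tends to zero in $C^r$, uniformly in $(\zeta,z)$.

Let $|z|=1$ and $t=px+y$. Substitute $\psi_n=u_n\phi_n$ and $\xi_n=u_{n-1}u_n(\phi_n-\phi_{n-1})/\omega$, where $u_n=u(x+n\alpha)$. The eigenvalue equation for $V_{\zeta,z}$ at energy $E_\zeta$ becomes
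\[
\xi_{n+1}=\xi_n-\omega\,\sigma(x+n\alpha)\,w(t+n\omega)\,\phi_n,\qquad
\phi_{n+1}=\phi_n+\omega\,\rho(x+n\alpha)\,\xi_{n+1}.
\]
The Birkhoff averages of $\rho$ and $\sigma$ tend to $1$ uniformly in $(x,\zeta)$. So, for $n_0\omega\le1$, the matrix of $n_0$ steps is
\[
I+n_0\omega\left[\begin{pmatrix}0&1\\-w(t)&0\end{pmatrix}+o(1)\right]+O(n_0^2\omega^2),
\]
where $o(1)\to0$ as $n_0\to\infty$. Multiply these matrices, and let first $\omega\to0$ and then $n_0\to\infty$. It follows that the matrix of $\lfloor1/\omega\rfloor$ steps is $\mathcal M(t)+o(1)$ as $\omega\to0$, uniformly in $(x,y,\zeta)$.

These steps move $t$ by $O(\omega)$ modulo $1$. Apply the cone criterion to narrow cones around the eigenlines of $\mathcal M(t)$. For small $\omega$ the cocycle is uniformly hyperbolic, and its stable direction at $x=0$, in the coordinates $(\phi_0,\xi_0)$, is uniformly close to $\mathcal L(y)$. Let $\Theta(\zeta,\cdot)$ be the change to these coordinates followed by $\mathcal L(y)\mapsto e^{2\pi iy}$. This gives the inequality in \eqref{wind}.

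The function $N_{V_{\zeta,z}}(E_\zeta)$ is continuous on the connected set $Z\times\partial\D$. By gap labelling it takes countably many values, so it is constant. It is less than $1$, because $w>0$ raises the top of the spectrum. It tends to $N_{V_\zeta}(E_\zeta)=1$ as $\omega\to0$. So it equals $\{k\alpha\}$ for some $k$ as required.
\end{proof}

\subsection{The fixed point argument}
Let $\lambda_1,\lambda_2,\dots$ list each element of $\Lambda$ infinitely often. Fix $v_0\in C^\infty(\T)$ and $r_0\ge1$. We construct continuous maps $v_j:\D^j\to C^\infty(\T)$ with
\[
\|v_j(\zeta,z)-v_{j-1}(\zeta)\|_{C^{r_0+j}}<\delta_j,
\]
where $\delta_j>0$ may be prescribed once $v_{j-1}$ is known.

Put $r=r_0+j$. The potentials $\lambda_jv_{j-1}(\zeta)$, $\zeta\in\D^{j-1}$, form a compact subset of $C^\infty(\T)$. So in Theorem~\ref{ground} we may take $M=M_0^q$, with $M_0$ independent of $\zeta$ and $q$. Since $\beta(\alpha)=\infty$, that theorem applies to all $\zeta$ with one and the same $q$, and with $h$ as small as we like.

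The conditions \eqref{cone} are convex in $u$, and for fixed $u$ they are open in $V$. A finite partition of unity on $\D^{j-1}$ therefore gives solutions $u_\zeta$ of \eqref{cone} that depend continuously on $\zeta$. Let $W_\zeta$ be the corresponding perturbations. Apply Lemma~\ref{loop} to $V_\zeta=\lambda_jv_{j-1}(\zeta)-W_\zeta$ and set $v_j(\zeta,z)=V_{\zeta,z}/\lambda_j$. Call the resulting data $k_j$, $\Theta_j$ and $E_j(\zeta)$. Since $\{k_j\alpha\}$ can be taken arbitrarily close to $1$, we may make the $k_j$ distinct.

By compactness, \eqref{wind} survives all sufficiently small uniform perturbations of $V$. Choose the $\delta_j$ to decrease fast enough. Then $v_j$ converges to a continuous map $v:\D^{\mathbb N}\to C^\infty(\T)$, with values as $C^{r_0}$-close to $v_0$ as we wish. Moreover, whenever $|z_j|=1$, \eqref{wind} holds with the data of step $j$ for $V=\lambda_jv(\mathbf z)$, $\zeta=(z_1,\dots,z_{j-1})$ and $z=z_j$.

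Write $G_{k_j}(\lambda_jv(\mathbf z))=[a_j(\mathbf z),b_j(\mathbf z)]$. By Tietze's theorem there is a continuous $\vartheta_j:\D^{\mathbb N}\to(0,1)$ such that $e_j=a_j+\vartheta_j(b_j-a_j)$ equals $E_j(\zeta)$ on $\{|z_j|=1\}$. Define
\[
\mathcal F_j(\mathbf z)=(b_j-a_j)\,\Theta_j\big(\zeta,s(\lambda_jv(\mathbf z),e_j)\big)\quad\text{if }b_j>a_j,
\]
and $\mathcal F_j=0$ otherwise. Then $\mathcal F_j$ is continuous, $|\mathcal F_j|$ is the length of the gap, and $\re(\bar z_j\mathcal F_j)>0$ when $|z_j|=1$.

Let $\Pi:\mathbb C\to\D$ be the radial retraction. By the Schauder--Tychonoff theorem, the map $\mathbf z\mapsto(\Pi(z_j-\mathcal F_j(\mathbf z)))_{j\ge1}$ has a fixed point $\mathbf z$. If $\mathcal F_j(\mathbf z)\ne0$, then $|z_j|=1$ and $\mathcal F_j(\mathbf z)$ is a negative multiple of $z_j$, which is impossible. So $G_{k_j}(\lambda_jv(\mathbf z))$ is collapsed for every $j$. \qed

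\section{Proof of Theorem \ref{threshold}}

\begin{lemma}\label{one}
Let $\alpha$ be any irrational number. A smooth $V$ that has a ground state is a $C^\infty$ limit of potentials with a collapsed gap.
\end{lemma}

\begin{proof}
Let $u$ be the ground state and $E=E_V$. For small $\kappa>0$ put
\begin{gather*}
\theta(x)=\arcsin\frac{\kappa}{u(x)u(x+\alpha)},\\
V_\kappa(x)=E-\frac{u(x+\alpha)\cos\theta(x)+u(x-\alpha)\cos\theta(x-\alpha)}{u(x)}.
\end{gather*}
Then $V_\kappa\to V$ in $C^\infty$ as $\kappa\to0$. The transfer matrix of $V_\kappa$ at energy $E$ sends
\[
U(x)=\big(u(x),\,u(x-\alpha)e^{-i\theta(x-\alpha)}\big)
\]
to $e^{i\theta(x)}U(x+\alpha)$. Thus the cocycle consists of rotations in the frame $(\re U,\operatorname{Im}U)$. Counting sign changes gives $N_{V_\kappa}(E)=1-\frac1\pi\int\theta$. So there are arbitrarily small $\kappa>0$ for which $E\in G_k(V_\kappa)$ for some $k\ne0$.

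As the energy varies, the second iterate of a Schr\"odinger cocycle turns every direction with nonzero speed of a fixed sign (see \cite{AK}). Indeed, the speed is a positive multiple of $\psi_0^2+\psi_1^2$ for the corresponding solution $\psi$. In our frame, the lifted two-step circle map at $E$ is a translation. For small $s$, the map at $E+s$ differs from it by at least $c|s|$, always in the same direction. These differences add up along orbits, so the rotation numbers at $E+s$ and $E$ differ for small $s\ne0$. Hence $G_k(V_\kappa)=\{E\}$.
\end{proof}

Let $v\in\mathcal U$. Where $|\cos2\pi x|\ge1/2$ we have $|v''|\ge2\pi^2-1$. Where $|\sin2\pi x|\ge1/2$ we have $|v'|\ge\pi-1$, and $v'$ has the sign of $-\sin2\pi x$. So $v$ is cosine-type, and the constants of Section~\ref{setup} are uniform on $\mathcal U$. Since $B(\alpha)\ge\log2$, Theorem~\ref{gaps} gives the upper bound.

For the lower bound, let $\lambda\ge2$ and suppose that $B(\alpha)>C\log\lambda$. Then $h=\|q\alpha\|_\T<\lambda^{-Cq}$ for some $q$. Take $V=\lambda\cos2\pi(\cdot)$, $r=2$ and $M=\lambda^{C'q}$, with $C'$ a suitable absolute constant. If $C$ is large, Theorem~\ref{ground} applies and gives $\|W\|_{C^2}\le1$. So $(V-W)/\lambda$ is interior to $\mathcal U$. By Lemma~\ref{one}, some $v\in\mathcal U$ has a collapsed gap at coupling $\lambda$. Consequently $B(\alpha)\le C\log\lambda$ for every $\lambda>\lambda_*(\alpha)$. \qed

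\section{Proof of Theorem \ref{ground}}

Since $\cH_V$ is unchanged by $\alpha\mapsto-\alpha$, we may assume $q\alpha\equiv h\pmod1$. Put $E=E_V$. In this section $C$ depends only on $r$. We write $g=\cO(h^n)$ if $g$ and its $x$-derivatives, up to the order needed, are bounded by $M^Ch^n$. The number of operations below is bounded in terms of $r$, and each costs a bounded number of derivatives. This determines $r'$. The constant $C_r$ is chosen last, so that every quantity $M^Ch$ that occurs is small.

\subsection{Reduction to a difference equation with step $h$}
Let $\Delta_n(x)=\det(E-H_{\alpha,V,x})_{[1,n]}$, with $\Delta_0=1$ and $\Delta_{-1}=0$. These determinants are nonnegative because $E=\max\Sigma_V$. The recursion
\[
\Delta_{n+1}+\Delta_{n-1}=(E-V(x+(n+1)\alpha))\Delta_n
\]
therefore gives $\Delta_n\ge\Delta_{n-1}/(2+2\|V\|_\infty)$. Also, $\Delta_n$ is an entry of a product of $n$ transfer matrices. Hence
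\begin{equation}\label{dets}
\Delta_n\ge M^{-C},\qquad\Delta_n=\cO(1)\qquad(0\le n\le2q).
\end{equation}

Given a positive $f\in C^\infty(\T)$, let $\psi_x$ be the sequence that has $\psi_x(nq)=f(x+nh)$ and solves $(H_{\alpha,V,x}-E)\psi_x=0$ off $q\Z$. Explicitly, $\psi_x(j+q)=\psi_{x+h}(j)$ and
\begin{equation}\label{psi}
\psi_x(j)=\frac{\Delta_{q-1-j}(x+j\alpha)f(x)+\Delta_{j-1}(x)f(x+h)}{\Delta_{q-1}(x)},\qquad0\le j\le q .
\end{equation}
Set
\[
u(x)=\sum_{j=0}^{q-1}\psi_{x-j\alpha}(j)\ge f(x).
\]
The summand is $q$-periodic in $j$. Shifting the index of summation gives
\[
(\cH_V-E)u(x)=\sum_{j=0}^{q-1}\big[(H_{\alpha,V,x-j\alpha}-E)\psi_{x-j\alpha}\big](j).
\]
Only the term $j=0$ survives. Thus
\begin{equation}\label{J}
(\cH_V-E)u(x)=Jf(x):=a(x)f(x+h)+a(x-h)f(x-h)-b(x)f(x),
\end{equation}
where
\[
a(x)=\frac1{\Delta_{q-1}(x)},\qquad b(x)=\frac{\Delta_{2q-1}(x-h)}{\Delta_{q-1}(x)\Delta_{q-1}(x-h)}.
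\]
Here $b$ is the Schur complement of $(E-H_{\alpha,V,x})_{(-q,q)}$ onto $\{0\}$. By \eqref{dets}, $a$ and $b$ are $\cO(1)$ and at least $M^{-C}$.

\subsection{An interpolating differential equation}
We now embed $Jf=0$ in a differential equation, to high order in $h$, in the spirit of averaging theory \cite{Nei}. The entire function $\gamma\mapsto\cosh\sqrt\gamma$ maps $(-\pi^2/4,\infty)$ onto $(0,\infty)$ with derivative at least $1/\pi$. So the equation $2a\cosh\sqrt\gamma=b$ defines a function $\gamma(x)>-\pi^2/4$, with $\gamma=\cO(1)$ and $|\gamma|\le C\log^2M$.

Let $c=(c_0,c_1)=(\gamma,0)+\cO(h)$ be a pair of smooth real functions on $\T$. Let the row vector $Y_x(t)$ solve
\begin{equation}\label{ode}
\ddot Y=c_0(x+th)Y+c_1(x+th)\dot Y,\qquad Y(0)=(1,0),\quad\dot Y(0)=(0,1),
\end{equation}
and put
\[
\Psi(c)(x)=a(x)Y_x(1)+a(x-h)Y_x(-1)-b(x)Y_x(0).
\]
Gronwall's inequality for $(Y,\dot Y/\log M)$ bounds the propagators of \eqref{ode} on $[-1,1]$ by $M^C$. By Duhamel's formula, their derivatives in $x$ and their variations with respect to $c$ obey bounds of the same form. In particular, replacing $c(x+th)$ by $(\gamma(x),0)$ changes the propagators by $\cO(h)$.

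For constant coefficients, a direct computation gives
\[
Y(1)+Y(-1)=\Big(2\cosh\sqrt{c_0},\ c_1\frac{\sinh\sqrt{c_0}}{\sqrt{c_0}}\Big)+O(c_1^2).
\]
The derivative of this expression in $c$ at $(\gamma,0)$ is $\sinh\sqrt\gamma/\sqrt\gamma$ times the identity. It follows that $\Psi(\gamma,0)=\cO(h)$, and that for $d=\cO(h^n)$ with $n\ge1$,
\[
\Psi(c+d)=\Psi(c)+a\,\frac{\sinh\sqrt\gamma}{\sqrt\gamma}\,d+\cO(h^{n+1}).
\]
Indeed, the quadratic remainder is $\cO(h^{2n})$. In the linear term we have replaced $c(x+th)$, $d(x+th)$ and $a(x-h)$ by $(\gamma(x),0)$, $d(x)$ and $a(x)$, at a cost $\cO(h^{n+1})$.

The coefficient of $d$ is at least $2a/\pi\ge M^{-C}$. So if $\Psi(c)=\cO(h^n)$, we can choose $d=\cO(h^n)$ with $\Psi(c+d)=\cO(h^{n+1})$. After $3r+1$ corrections we have
\begin{equation}\label{Psi}
c=(\gamma,0)+\cO(h),\qquad\Psi(c)=\cO(h^{3r+2}).
\end{equation}

\subsection{The principal eigenfunction}
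By the Krein--Rutman theorem, there are $\kappa\in\R$ and a positive $f\in C^\infty(\T)$ with
\[
h^2f''=(c_0+\kappa)f+c_1hf'.
\]
Evaluating at a maximum and at a minimum of $f$ gives $|\kappa|\le\|c_0\|_\infty$. The function $g=hf'/f$ satisfies $hg'+g^2=c_0+\kappa+c_1g$. Evaluating at its extrema gives $|g|\le C\log M$. From this and the differentiated equation,
\begin{equation}\label{harnack}
M^{-C}\le\frac{f(x+th)}{f(x)}\le M^C\quad(|t|\le1),\qquad|f^{(j)}|\le M^Ch^{-j}f\quad(j\le r+1).
\end{equation}

The function $t\mapsto f(x+th)$ solves the equation in \eqref{ode} with the extra term $\kappa f(x+th)$. Variation of constants gives
\begin{equation}\label{peano}
Jf(x)=\Psi(c)(x)\binom{f(x)}{hf'(x)}+\kappa\int_{-1}^1p_x(t)f(x+th)\,dt,
\end{equation}
with a kernel
\[
p_x(t)=a(x)\frac{\sinh(\sqrt{\gamma(x)}\,(1-|t|))}{\sqrt{\gamma(x)}}+\cO(h).
\]
The main term of $p_x(t)$ is at least $\frac2\pi a(x)(1-|t|)$. By \eqref{harnack}, the integral in \eqref{peano} is therefore at least $M^{-C}f(x)$.

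Let $u$ be built from this $f$, and let $W=Jf/u$. By \eqref{J} and \eqref{top}, $E_{V-W}=E_V$. A function $W$ of strict sign would move the top of the spectrum, so $Jf$ vanishes somewhere. At such a point, \eqref{Psi}--\eqref{peano} give $|\kappa|\le M^Ch^{3r+2}$. Differentiating \eqref{peano} now yields
\[
|(Jf)^{(j)}|\le M^Ch^{3r+2-j}f<h^{2r+1}u\qquad(0\le j\le r).
\]
By \eqref{dets} and \eqref{psi}, $u$ is a sum of translates of $f$ with coefficients that are $\cO(1)$ and at least $M^{-C}$. Hence $|u^{(j)}|\le M^Ch^{-j}u<h^{-2j}u$ for $1\le j\le r$. This proves \eqref{cone}. The last assertion of the theorem follows from the Leibniz rule and \eqref{top}. \qed

\section{Proof of Theorem \ref{induction}}\label{pfind}

We return to the notation of Section~\ref{setup}. A hat marks objects of the next stage. The following two lemmas are proved in the Appendix.

\begin{lemma}\label{props}
If $R_0\supset\dots\supset R_n$ are stages satisfying \eqref{radii}, then $R_n$ satisfies {\rm(P1)} and {\rm(P2)}.
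\end{lemma}

\begin{lemma}\label{elim}
Let $R$ be a stage satisfying {\rm(P2)}, let $\hat R\subset R$ be a union of one or two arcs, and let $\ell^{1000}\le\hat\ell\le\ell^{10}$. Put $Q=S\setminus\hat S$. If $\|\tilde F_Q^{-1}\|\le\hat\ell^{-3}$, then
\[
\|A_{\hat S^c}^{-1}\|\le\hat\ell^{-4},\qquad
\nu(A_{\hat S^c})=\nu(A_{S^c})+\nu(\tilde F_Q),\qquad
|A[\hat S]-\tilde F[\hat S]|_2\le\hat\ell^5 .
\]
\end{lemma}

So at each step we must bound $\tilde F_Q^{-1}$ and compute $\nu(\tilde F_Q)$. The remaining inequalities in (H1), (H3) and (H4) need only be checked for $\tilde F[\hat S]$, with a factor $2$ to spare. Since $\tilde F$ is block diagonal, these are statements about matrices of size at most two, and $\nu(\tilde F_Q)$ is computed by equidistribution. Note that $\hat K\ge K^{10}$.

\subsection{The initial stage}
Suppose first that $E-\min v\le\ell_*^3/2$. Take Case 0 with $c=x_{\min}$ and $\ell=\ell_*$. Then $v''\ge c_v$ on $R$ and $v-E\ge\ell^3$ off $R$.

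Otherwise take Case 1 with $\ell=\ell_*^{100}$, where $v(c_\pm)=E$ and $\pm v'(c_\pm)>0$. The points $c_\pm$ are at distance at least $\ell_*^{3/2}$ from the critical points. So $|v'|\ge\ell_*^2$ on $R$, and $|v-E|\ge\ell^3$ off $R$. Condition \eqref{nonres} holds because $T<1$. Off $R$, the function $v-E$ is negative exactly on the arc from $c_-+\ell$ to $c_+-\ell$.

In both cases $\eps\le\ell^{20}$. Hence $\|A_{S^c}^{-1}\|\le\ell^{-4}$, and $A_{S^c}$ has the inertia of its diagonal. By \eqref{inv}, $|\Phi-(v-E)|_2\le\ell^5$. This gives (H1)--(H4).

\subsection{The step from Case 1}
By Remark~\ref{model}, $\tilde f_\pm$ has a zero $z_\pm$ with $|z_\pm-c_\pm|\le4K\ell^3$. There are two possibilities.

\smallskip
\textbf{(a) No resonance appears:} $\|z_+-z_--j\alpha\|_\T>2\ell^{20}$ for all $|j|\le20T$. Take Case 1 with $\hat\ell=\ell^{20}$ and $\hat c_\pm=z_\pm$. Then \eqref{nonres} holds for the new stage.

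\smallskip
\textbf{(b) A resonance appears:} $\|z_+-z_--m\alpha\|_\T\le2\ell^{20}$ for some $|m|\le20T$. By \eqref{nonres}, $m\ne0$. Put $\hat\ell=\ell^{10}$, so that $|m|\le2\hat T$. The function
\[
d(x)=\tilde f_-(x)\tilde f_+(x+m\alpha)
\]
vanishes at $z_-$ and at $z_+-m\alpha$, doubly if these points coincide. So it has a critical point $\hat c$ between them. Take Case 2 with $\hat c_-=\hat c$ and $\hat c_+=\hat c+m\alpha$.

The new block of $\tilde F[\hat S]$ is diagonal with determinant $d$. We have $d(\hat c)\le CK^2\ell^{40}\le\hat\ell^3/2$, and on $I(\hat c,\hat\ell)$,
\[
d''\le-\frac1{2K^2}+CK^2\hat\ell\le-\frac2{\hat K}.
\]
This gives (H4).

\smallskip
In both (a) and (b), $\hat I_\pm\subset I_\pm$, and (H3) and the bound on $\hat\Phi$ follow from Remark~\ref{model}. On $I_\pm\setminus\hat I_\pm$ we have $|\tilde f_\pm|\ge\hat\ell/4K$, so Lemma~\ref{elim} applies. The eliminated entries are negative to the right of $\hat I_-$ and to the left of $\hat I_+$. Thus
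\[
\nu(\tilde F_Q)=(c_-+\ell-\hat c_--\hat\ell)+(\hat c_+-\hat\ell-c_++\ell).
\]
Adding $c_+-c_--2\ell$ gives (H2) for the new stage.

\subsection{The step from Cases 0 and 2}
On $\Omega$ we have $-CK^2\le\tilde D''\le-1/2K$. By Remark~\ref{model}, $\tilde D$ attains its maximum at a point $z$ with $|z-c|\le4K\ell^3$, and $\tilde D(z)\le3\ell^3$. We shall use the bound $\|\tilde\Phi^{-1}\|\le2K/|\tilde D|$.

\smallskip
\textbf{(a) The maximum is small:} $\tilde D(z)\le\ell^{30}/2$. Keep the same case and the same $m$, with $\hat c=z$ and $\hat\ell=\ell^{10}$. Each block is kept whole or eliminated whole. So (H3), (H4) and the bound on $\hat\Phi$ are immediate.

On $\Omega\setminus\hat\Omega$ we have $\tilde D\le\hat\ell^3-\hat\ell^2/4K\le-\hat\ell^2/5K$, so Lemma~\ref{elim} applies. In Case 0 the eliminated entries are positive. In Case 2 each eliminated block has one negative eigenvalue, so $\nu(\tilde F_Q)=2\ell-2\hat\ell$. In both cases (H2) is preserved.

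\smallskip
\textbf{(b) Two zeros separate:} $\tilde D(z)>\ell^{30}/2$. The bounds on $\tilde D''$ show that $\tilde D$ has two zeros $y_1<z<y_2$, with
\begin{equation}\label{zeros}
\ell^{16}\le|y_i-z|\le\frac\ell4,\qquad|\tilde D'(y_i)|\ge\ell^{16},\qquad|\tilde D(x)|\ge\frac{|x-y_1||x-y_2|}{4K}.
\end{equation}
We pass to Case 1 with $\hat\ell=\ell^{1000}$, so $\hat K=\ell^{-100}$. Blocks whose base point lies outside $I(y_1,\hat\ell)\cup I(y_2,\hat\ell)$ will be eliminated whole. By \eqref{zeros}, their inverses are bounded by $\hat\ell^{-3}$.

In Case 0 take $\hat c_-=y_1$ and $\hat c_+=y_2$. The entry $-\tilde D$ decreases at $y_1$, increases at $y_2$, and is negative between them. So $\nu(\tilde F_Q)=y_2-y_1-2\hat\ell$, and (H1)--(H3) follow.

In Case 2, the numbers $\tilde f_\pm(z)$ have a common sign $\sigma$, because $\tilde D(z)>0$. The matrix $\tilde\Phi$ is definite of sign $\sigma$ on $(y_1,y_2)$ and indefinite outside $[y_1,y_2]$. Put
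\[
(y_-,y_+)=\begin{cases}(y_2,y_1),&\sigma=+1,\\(y_1,y_2),&\sigma=-1,\end{cases}
\qquad\hat c_-=y_-,\qquad\hat c_+=y_++m\alpha .
\]
For $x\in I(y_-,\hat\ell)$, this keeps the site $0$ of the block and eliminates the entry $\tilde f_+$. For $x\in I(y_+,\hat\ell)$, it keeps the site $m$ and eliminates $\tilde f_-$.

By our choice, $\sigma\tilde f_\mp$ increases as $x$ moves from $z$ to $y_\pm$. So $\sigma\tilde f_\mp\ge\ell^{17}$ on $I(y_\pm,\hat\ell)$, and Lemma~\ref{elim} applies. The remaining entry is $g_\pm=\tilde D/\tilde f_\mp$. By \eqref{inv} and \eqref{zeros},
\[
|g_\pm|_2\le\ell^{-52},\qquad g_\pm(y_\pm)=0,\qquad
\pm g_\pm'(y_\pm)=\left|\frac{\tilde D'(y_\pm)}{\tilde f_\mp(y_\pm)}\right|\ge2\ell^{17}.
\]
Hence $\pm g_\pm'\ge\ell^{17}$ on $I(y_\pm,\hat\ell)$. This gives (H1) and (H3).

We now count the eliminated negative eigenvalues. If $\sigma=+1$, there is one for each base point outside $[y_1-\hat\ell,y_2+\hat\ell]$, and none otherwise. If $\sigma=-1$, there are two for each base point in $[y_1+\hat\ell,y_2-\hat\ell]$, and one otherwise. In both cases
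\[
\nu(\tilde F_Q)=2\ell-2\hat\ell+y_+-y_- .
\]
Adding $m\alpha-2\ell$ gives (H2).

It remains to check \eqref{nonres}. With $m=0$ in Case 0, we have
\[
\hat c_+-\hat c_--j\alpha=(m-j)\alpha\pm(y_2-y_1),\qquad2\hat\ell<y_2-y_1\le\ell/2 .
\]
This settles $j=m$. If $j\ne m$ and $|j|\le\hat T=1000T$, then $\|(m-j)\alpha\|_\T\ge\ell^{1/2}$ by \eqref{arith}, which is enough.

In every case we have constructed the next stage. Lemma~\ref{props} supplies (P1) and (P2) for it, and the induction continues. \qed

\appendix
\section{Proofs of the lemmas of Section \ref{pfind}}

\noindent\textbf{Proof of Lemma \ref{props}.}
Let $a<b$ be consecutive in $S=S_n$ and put $L=b-a$. We first claim that
\begin{equation}\label{detlow}
|\det A_{(a,b)}|\ge e^{-CB(L+T)}.
\end{equation}
Put $u_i=\log(1/\ell_i)$ and $n_i=\#(S_i\cap(a,b))$. Since $a,b\in S_i$, the matrix $A_{(a,b)\setminus S_i}$ is a direct summand of $A_{S_i^c}$. So its inverse has norm at most $e^{4u_i}$.

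The ratio $\det A_{(a,b)\setminus S_{i+1}}/\det A_{(a,b)\setminus S_i}$ is the determinant of a Schur complement of size $n_i$. By \eqref{schur}, the inverse of that complement has norm at most $e^{4u_{i+1}}$. Using \eqref{radii}, we obtain
\[
-\log|\det A_{(a,b)}|\le4u_0L+4\sum_{i<n}u_{i+1}n_i\le400BL+4000\sum_{i<n}u_in_i .
\]

Let $q$ be the largest continued fraction denominator of $\alpha$ with $q\le L$. We split the last sum in two, and use that the $u_i$ grow at least geometrically.
\begin{itemize}
\item Suppose $2\ell_i\le\|q\alpha\|_\T$. By the best approximation property, each arc of $R_i$ is visited at most once, so $n_i\le2$. These indices contribute $\lesssim u_n\lesssim BT$.
\item Suppose $2\ell_i>\|q\alpha\|_\T\ge e^{-Bq}$. Then $u_i\le2Bq$. By the Denjoy--Koksma inequality, any $q$ consecutive integers contain at most $4q\ell_i+4$ points of $S_i$. So $n_i\le8L\ell_i+8L/q$. These indices contribute $\lesssim L\sum_iu_i\ell_i+(L/q)Bq\lesssim BL$.
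\end{itemize}
This proves \eqref{detlow}.

For $\eta\ge0$ put $F^{i\eta}=(A-i\eta)[S]$. By Cramer's rule,
\[
F^{i\eta}_{ab}=\pm\,\eps^L/\det(A_{(a,b)}-i\eta).
\]
Since $\|A\|\le3$, this gives the lower bound in (P1). Because $A_{(a,b)}$ is self-adjoint, subtracting $i\eta$ can only increase the modulus of its determinant and decrease the norm of its inverse. The first two logarithmic derivatives of the determinant are traces, and are $\lesssim L\ell^{-4}$ and $\lesssim L\ell^{-8}$ respectively. Hence
\begin{equation}\label{hop}
|F^{i\eta}_{ab}|_2\le\eps^Le^{CB(L+T)}\qquad\text{for all }\eta\ge0 .
\end{equation}
This proves (P1). If $a$ and $b$ lie in different blocks, then $L>T$, and \eqref{large} bounds the right side of \eqref{hop} by $\eps^{T/2}$. In particular,
\begin{equation}\label{offblock}
\Big|F-\bigoplus\Phi(x+n\alpha)\Big|_2\lesssim\eps^{T/2}.
\end{equation}

For (P2), take $\eta=\eps^{T/5}$ and let $\tilde\Phi(x)$ be the entrywise real part of $(A(x)-i\eta)[P]$. This definition does not involve $S(x)$, so $\tilde\Phi$ is a real symmetric $C^2$ function. For $x\in\Omega$ and $Q=S\setminus P$,
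\[
(A-i\eta)[P]=F^{i\eta}_P-F^{i\eta}_{PQ}\,(F^{i\eta}_Q)^{-1}F^{i\eta}_{QP}.
\]
By \eqref{schur}, $(F^{i\eta}_Q)^{-1}$ is a compression of $(A_{P^c}-i\eta)^{-1}$. So $|(F_Q^{i\eta})^{-1}|_2\lesssim\eta^{-3}$ by \eqref{inv}, and the last term above is $\lesssim\eps^T\eta^{-3}=\eta^2$ in the norm $|\cdot|_2$.

The resolvent identity and \eqref{inv} give $|F^{i\eta}-F|_2\lesssim\eta\ell^{-24}$. Thus $|\tilde\Phi-\Phi|_2\lesssim\eta\ell^{-24}$. Since $\eta=\tau^{6/5}$, (P2) follows from \eqref{arith} and \eqref{offblock}. \qed

\medskip
\noindent\textbf{Proof of Lemma \ref{elim}.}
By \eqref{arith}, $\|F_Q-\tilde F_Q\|\le\tau\le\hat\ell^{100}$. So $\|F_Q^{-1}\|\le2\hat\ell^{-3}$. Moreover $\tilde F_Q-\tau\le F_Q\le\tilde F_Q+\tau$, and the blocks of $\tilde F_Q\pm\tau$ have the same inertia as those of $\tilde F_Q$. Hence $\nu(F_Q)=\nu(\tilde F_Q)$.

Now $F_Q=A_{\hat S^c}[Q]$. By \eqref{schur}, $\|A_{\hat S^c}^{-1}\|\le C\ell^{-8}\hat\ell^{-3}\le\hat\ell^{-4}$, and \eqref{inertia} gives the formula for $\nu$.

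Finally, $A[\hat S]=F[\hat S]$. We have $|F|_2,|\tilde F|_2\lesssim K$, so $|F_Q^{-1}|_2,|\tilde F_Q^{-1}|_2\lesssim K^2\hat\ell^{-9}$ by \eqref{inv}. The resolvent identity gives $|F[\hat S]-\tilde F[\hat S]|_2\le C\tau K^6\hat\ell^{-18}\le\hat\ell^5$. \qed

\end{document}
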